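\documentclass{amsart}

\usepackage{amsfonts, amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}
\def\Re{\mathrm{Re}}
\def\Im{\mathrm{Im}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\Sp{{\mathbb S}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cN{{\mathcal N}}
\def\cT{{\mathcal T}}

\begin{document}

\subjclass{Primary 35B45; Secondary 35L05}
\keywords{Strichartz estimates; wave equation; sharp constants}
\title[The sharp $L^4$ Strichartz estimate for the wave equation]{The sharp $L^4$ Strichartz estimate for the wave equation in all higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $d\ge6$ we find the best constant, and all the maximisers, in the Strichartz estimate which bounds the $L^4_{t,x}(\R^{d+1})$ norm of a free wave by the Sobolev norm of its data. Together with the known cases $d=3,4,5$, this proves a conjecture of Bez, Jeavons, Ozawa and Saito.
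\end{abstract}

\section{Introduction}

Let $d\ge3$ and let $u$ solve $\partial_{tt}u=\Delta u$ on $\R^{d+1}$. The estimate of Strichartz \cite{st}, with interpolation and Sobolev embedding, gives
\begin{equation}\label{stri}
\|u\|_{L^4_{t,x}(\R^{d+1})}\le C\Big(\|u(0)\|^2_{\dot H^s(\R^d)}+\|\partial_tu(0)\|^2_{\dot H^{s-1}(\R^d)}\Big)^{1/2},\quad s=\frac{d-1}4,
\end{equation}
and scaling allows no other value of $s$. Our conventions are $\|f\|_{\dot H^s}=\|(-\Delta)^{s/2}f\|_{L^2}$ and $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}\,dx$. We split $u=u_++u_-$ into the one-sided waves $u_\pm=e^{\pm it\sqrt{-\Delta}}f_\pm$.

The best constant in \eqref{stri} was found by Foschi \cite{Foschi} for $d=3$, by Bez and Rogers \cite{BR} for $d=5$, where the norm of the data is the energy, and by Bez and Jeavons \cite{BJ} for $d=4$. In each case $\widehat f(\xi)=|\xi|^{-1}e^{-|\xi|}$ maximises the one-sided estimate. Bez, Jeavons, Ozawa and Saito \cite{BJOS} conjectured that this persists for all $d\ge3$. We prove their conjecture.

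\begin{theorem}\label{main}
Let $d\ge4$ and $s=\frac{d-1}4$. Then
\begin{equation}\label{one}
\big\|e^{it\sqrt{-\Delta}}f\big\|^4_{L^4_{t,x}(\R^{d+1})}\le \mathrm{C}_d\,\|f\|^4_{\dot H^s(\R^d)},\qquad
\mathrm{C}_d=\frac{\Gamma(d-2)}{2\pi^{\frac{d-1}2}\Gamma(\frac{3d-5}2)}.
\end{equation}
The constant is sharp. A nonzero $f$ gives equality precisely when
$$
|\xi|\widehat f(\xi)=\exp(a|\xi|+ib\cdot\xi+c)
$$
for some $a,c\in\C$ and $b\in\R^d$ with $\Re(a)<0$.
\end{theorem}

The new cases are $d\ge6$, and these are the ones proved below. The sharp form of \eqref{stri} follows.

\begin{corollary}\label{cor}
For $d\ge4$, the best constant in \eqref{stri} is $(\frac38\mathrm{C}_d)^{1/4}$. The maximisers form the orbit of the solution with data
$$
\big(u(0),\partial_tu(0)\big)=\Big(0,(1+|\cdot|^2)^{-\frac{d+1}2}\Big)
$$
under space-time translations, the scalings $u\to\lambda_1u(\lambda_2t,\lambda_2x)$ with $\lambda_1,\lambda_2>0$, and the phase changes $u\to e^{i\theta_+}u_++e^{i\theta_-}u_-$.
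\end{corollary}

The earlier results rest on the sharp bilinear inequality of \cite[Theorem 1.1]{BR}, which is due to Foschi when $d=3$. For two equal waves it states that
\begin{equation}\label{BRineq}
\big\|e^{it\sqrt{-\Delta}}f\big\|_{L^4_{t,x}}^4\le\frac{|\Sp^{d-1}|}{2^{\frac{d-1}2}(2\pi)^{3d-1}}\int_{\R^{2d}}\prod_{j=1}^2|\widehat f(\xi_j)|^2|\xi_j|^{\frac{d-1}2}\Big(1-\frac{\xi_1\cdot\xi_2}{|\xi_1||\xi_2|}\Big)^{\frac{d-3}2}d\xi_1d\xi_2 .
\end{equation}
When the right-hand side is finite and nonzero, equality holds exactly for $|\xi|\widehat f(\xi)=\exp(a|\xi|+b\cdot\xi+c)$ with $a,c\in\C$, $b\in\C^d$ and $|\Re(b)|<-\Re(a)$.

For $d\le5$ the angular weight in \eqref{BRineq} is negative semidefinite on functions of mean zero, so it can be replaced by its average. As noted in \cite{BJ}, this fails once $d\ge6$. In fact, data concentrated near two antipodal directions make the right-hand side of \eqref{BRineq} exceed that of \eqref{one} by a factor which grows exponentially with $d$. For $d\ge6$ it was known that maximisers exist \cite{FVV}, and that \eqref{one} holds for radial data \cite{BJO}. Negro \cite{Negro} added a remainder term to the estimate for $d=5$. For results on the conformally invariant estimate, with data in $\dot H^{1/2}$, see \cite{GN,Negro0}. The present paper says nothing about exponents other than $4$.

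We show that the Fourier transform of a maximiser has radial modulus. Differentiating the Euler--Lagrange equation, we find a quadratic form in logarithmic derivatives whose expectation is nonpositive. This form is positive definite for most configurations of the two frequencies. The other configurations have small measure on the fibres of the convolution, so the Cauchy--Schwarz argument behind \eqref{BRineq} controls them, even though it loses an exponential factor.

The plan of identifying a maximiser by testing its variational conditions follows Frank and Lieb \cite{FL}. Quadratic forms in logarithmic derivatives are familiar from heat-flow proofs of sharp inequalities, such as \cite{CLL,BBCH}.

In Section~\ref{results} we state the symmetry theorem and deduce the two results above. Its proof has three parts. We differentiate the Euler--Lagrange equation in Section~\ref{EL}, bound the resulting form from below in Section~\ref{pointwise}, and average the errors in Section~\ref{averages}.

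\section{Main results}\label{results}

From now on $d\ge6$ and $\alpha=\frac{d-3}2$. For frequencies $\xi_j=r_j\omega_j$ with $\omega_j\in\Sp^{d-1}$, we write
\begin{gather*}
E=r_1+r_2,\quad P=\xi_1+\xi_2,\quad p=\frac{|P|}E,\quad q=1-p^2,\quad \gamma=\omega_1\cdot\omega_2,\\
e=\frac{\omega_1-\omega_2}{|\omega_1-\omega_2|},\quad z=\frac{e\cdot P}{|P|},\quad S=\frac{E}{2\sqrt{r_1r_2}},\quad T=\sqrt{S^2-1}.
\end{gather*}
The points $\omega_1,\omega_2$ are the ends of the chord through $P/E$ in direction $e$, so $(E,P,e)$ determines $(\xi_1,\xi_2)$. The squared distance from the origin to this chord is $c=\frac{1+\gamma}2$, and
\begin{equation}\label{geom}
c=p^2(1-z^2),\qquad 1-c=qS^2,\qquad T^2=p^2z^2/q.
\end{equation}
We normalise the angular weight to have mean one over $\Sp^{d-1}$ by setting
$$
K=K_d(1-c)^\alpha,\qquad K_d=\frac{\Gamma(\alpha+1)\Gamma(3\alpha+2)}{\Gamma(2\alpha+1)\Gamma(2\alpha+2)}.
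$$
Let $d\mu=|\xi|^{\alpha-1}d\xi$ and $d\nu=K\,d\mu(\xi_1)d\mu(\xi_2)$, and let $\|\cdot\|$ be the norm of $\cH=L^2(\mu)$. Note that $\nu$ is a multiple of the Lorentz invariant measure $(E^2-|P|^2)^\alpha(r_1r_2)^{-1}d\xi_1d\xi_2$. We denote by $\Pi$ the conditional expectation given $(E,P)$ with respect to $\nu$, and by $\langle\cdot\rangle$ the average over $e\in\Sp^{d-1}$ with $(E,P)$ fixed.

\begin{lemma}\label{fibre}
We have
$$
\frac{d\xi_1d\xi_2}{r_1r_2}=2^{2-d}(E^2-|P|^2)^\alpha q^{-1/2}S^{-d}\,dEdPde,\qquad \langle q^{-1/2}S^{-d}\rangle=1.
$$
Consequently, for $H\ge0$,
\begin{equation}\label{PiK}
\Pi(KH)=K_d\,q^{\alpha-\frac12}\langle S^{-3}H\rangle,\quad\text{and in particular}\quad \Pi(KS^2)\le K_d.
\end{equation}
\end{lemma}

\begin{proof}
If $\zeta\in e^\perp$ is the midpoint of the chord, then $d\omega_1d\omega_2=2^{d-1}(1-c)^{\alpha}d\zeta de$. Also $P/E=\zeta+(2r_1/E-1)\sqrt{1-c}\,e$. The first formula follows from polar coordinates and \eqref{geom}. As $S^2=1+p^2z^2/q$, the second is the identity $\langle(e\cdot Ae)^{-d/2}\rangle=(\det A)^{-1/2}$ for positive definite $A$. Thus $\Pi H=\langle q^{-1/2}S^{-d}H\rangle$, and \eqref{PiK} follows from $K=K_dq^\alpha S^{d-3}$.
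\end{proof}

Put $g=|\cdot|\widehat f$ and $Q(g)=\int|\Pi(g\otimes g)|^2d\nu$. By the lemma, the space-time Fourier transform of $(e^{it\sqrt{-\Delta}}f)^2$ at $(E,P)$ is
$$
(2\pi)^{1-d}2^{2-d}|\Sp^{d-1}|(E^2-|P|^2)^\alpha\,\Pi(g\otimes g).
$$
The duplication formula gives $\mathrm{C}_d=|\Sp^{d-1}|/(2(2\pi)^{d-1}K_d)$, so by Plancherel's theorem
$$
\big\|e^{it\sqrt{-\Delta}}f\big\|_{L^4_{t,x}}^4=(2\pi)^{-2d}\mathrm{C}_d\,Q(g),\qquad \|f\|_{\dot H^s}^2=(2\pi)^{-d}\|g\|^2.
$$
In this notation \eqref{BRineq} reads $Q(g)\le\int|g\otimes g|^2d\nu$, and we must show that $M=\sup_{\|g\|=1}Q(g)$ equals one. The function $e^{-|\xi|}$ shows that $M\ge1$.

\begin{theorem}\label{radial}
Let $d\ge6$. If $g\ge0$, $\|g\|=1$ and $Q(g)=M$, then $g$ is radial.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Fanelli, Vega and Visciglia \cite[Theorem 1.1 and Example 1.1]{FVV} proved that, for $\frac12<s<\frac d2$, the norm of $e^{it\sqrt{-\Delta}}:\dot H^s(\R^d)\to L^{2(d+1)/(d-2s)}_{t,x}$ is attained. So there exists $g$ with $\|g\|=1$ and $Q(g)=M$. For any such $g$ we have $Q(g)\le Q(|g|)$, so $|g|$ is radial by Theorem~\ref{radial}. Hence
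$$
1\le M=Q(g)\le\int|g\otimes g|^2d\nu=1.
$$
Thus $M=1$ and there is equality in \eqref{BRineq}. It follows that $g=\exp(a|\xi|+b\cdot\xi+c)$, with $\Re(b)=0$ because $|g|$ is radial. Conversely, every such function satisfies $Q(g)=\|g\|^4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The argument is that of \cite{Foschi,BR}. The Fourier transforms of $u_+^2$, $u_-^2$ and $u_+u_-$ have essentially disjoint supports. With $X_\pm=\|u_\pm\|_{L^4}^2$, this gives
$$
\|u\|_{L^4}^4=X_+^2+X_-^2+4\|u_+u_-\|_{L^2}^2\le X_+^2+X_-^2+4X_+X_-\le\tfrac32(X_++X_-)^2,
$$
with equality throughout exactly when $|u_+|=|u_-|$. The bound follows from Theorem~\ref{main}, since $2\|f_+\|^2_{\dot H^s}+2\|f_-\|_{\dot H^s}^2=\|u(0)\|_{\dot H^s}^2+\|\partial_tu(0)\|^2_{\dot H^{s-1}}$.

Equality holds exactly when $|u_+|=|u_-|$ and $|\xi|\widehat{f_\pm}=\exp(a_\pm|\xi|+ib_\pm\cdot\xi+c_\pm)$. For such data $|u_\pm|$ has its only global maximum at $(t_\pm,-b_\pm)$, where $t_\pm=\mp\Im(a_\pm)$. On the line $x=-b_\pm$ it is a fixed multiple of $e^{\Re(c_\pm)}|\Re(a_\pm)+i(t-t_\pm)|^{1-d}$. So $|u_+|=|u_-|$ forces $a_-=\overline{a_+}$, $b_-=b_+$ and $\Re(c_-)=\Re(c_+)$. These conditions are also sufficient, as they make $u_-$ a unimodular multiple of $\overline{u_+}$. They describe the stated orbit, because the Fourier transform of $(1+|\cdot|^2)^{-\frac{d+1}2}$ is a multiple of $e^{-|\xi|}$.
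\end{proof}

\section{Proof of Theorem \ref{radial} -- the Euler--Lagrange equation}\label{EL}

Fix $g$ as in Theorem~\ref{radial}, and put $G=g\otimes g$ and $F=\Pi G$. The Euler--Lagrange equation is $Mg=\cT(g,g,g)$, where
$$
\cT(h_1,h_2,h_3)(\xi_1)=\int\Pi(h_2\otimes h_3)(E,P)\,h_1(\xi_2)\,K\,d\mu(\xi_2).
$$
Since $\int h_0\cT(h_1,h_2,h_3)\,d\mu=\int\Pi(h_0\otimes h_1)\Pi(h_2\otimes h_3)\,d\nu$ and $K\le K_d$, this operator is bounded from $\cH^3$ to $\cH$. We begin with the regularity that we need. The first step of the proof is a bootstrap of the kind used in \cite{CS}.

\begin{lemma}\label{reg}
We have $r^{1/2}\nabla g\in\cH$, where $r=|\xi|$.
\end{lemma}

\begin{proof}
Let $\varphi(r)=(r+\varepsilon)^{-1/2}$. Then $\varphi(r_1)\le2S\varphi(E)$, and $\varphi(E)\le\varphi(r)$ for $r\le E$. By the Cauchy--Schwarz inequality and \eqref{PiK}, $|\Pi(S\,h_0\otimes h_1)|^2\le K_d\,\Pi(|h_0\otimes h_1|^2/K)$. By duality it follows that, uniformly in $\varepsilon>0$ and for each $i$,
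\begin{equation}\label{weighted}
\|\varphi\,\cT(h_1,h_2,h_3)\|\le C\|\varphi h_i\|\prod_{j\ne i}\|h_j\|.
\end{equation}
Write $g=g'+g''$ with $g''=g\mathbf 1_{r<\delta}$, and expand $\cT(g,g,g)$. Placing the weight on $g'$ whenever it occurs, we get $\|\varphi g\|\le C\|g''\|^2\|\varphi g\|+C\delta^{-1/2}$. Choosing $\delta$ small and letting $\varepsilon\to0$ shows that $r^{-1/2}g\in\cH$.

Next, the operator $\mathcal Lh=\cT(h,g,g)+2\cT(g,g,h)$ is compact on $\cH$. To see this, let $u_h$ be the wave corresponding to $h$. Writing the quadrilinear form in physical space gives $\|\mathcal Lh\|\le C\|u_gu_h\|_{L^2}$. The map $h\mapsto u_h$ is bounded into $L^4$, and compact into $L^2_{\rm loc}$ by Rellich's theorem. It remains to approximate $u_g$ in $L^4$ by bounded functions of compact support.

Let $g_\theta$ be $g$ composed with the Lorentz boost of the cone of rapidity $\theta$ in the $i$th direction. This defines a strongly continuous group on $\cH$ with generator $r\partial_i$. As $r^\alpha\cT$ is Lorentz covariant,
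$$
M\big(\cosh\theta+\omega^{(i)}\sinh\theta\big)^\alpha g_\theta=\cT(g_\theta,g_\theta,g_\theta),
$$
where $\omega^{(i)}$ is the $i$th coordinate of $\omega=\xi/r$. So $h_\theta=g_\theta-g$ satisfies $Mh_\theta=\mathcal Lh_\theta+O(\|h_\theta\|^2+|\theta|)$. Approximate $\mathcal L$ to within $M/2$ by a finite rank operator built from inner products with functions in $C_c^\infty(\R^d\setminus\{0\})$. These inner products with $h_\theta$ are $O(\theta)$, and therefore $\|h_\theta\|=O(\theta)$. It follows that $r\partial_ig\in\cH$ and that
$$
M\big(r\partial_ig+\alpha\omega^{(i)}g\big)=\mathcal L(r\partial_ig).
$$
Applying \eqref{weighted} with the weight on $g$ gives $r^{1/2}\partial_ig\in\cH$.
\end{proof}

Write $\nabla_j$ for the gradient in $\xi_j$, so that $\nabla_jF=\nabla_PF+\omega_j\partial_EF$. The vector fields $\xi_1\cdot\nabla_1+\xi_2\cdot\nabla_2$ and $r_1\nabla_1+r_2\nabla_2$ have constant divergence with respect to $\nu$. They act on functions of $(E,P)$ as $E\partial_E+P\cdot\nabla_P$ and $E\nabla_P+P\partial_E$, and so they commute with $\Pi$. The latter fields span the tangent space when $|P|<E$, so $F\in H^1_{\rm loc}$ there. Multiplying the commutation relations by $\partial_EF$ and $\nabla_PF$ and adding, we obtain
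\begin{equation}\label{Fid}
\sum_{j=1}^2r_j|\nabla_jF|^2=\Pi\Big(\sum_{j=1}^2r_j\nabla_jF\cdot\nabla_jG\Big).
\end{equation}
In particular, the left-hand side is a function of $(E,P)$. It is $\nu$-integrable by the Cauchy--Schwarz inequality and Lemma~\ref{reg}.

Let $\E$ denote expectation with respect to the probability measure $M^{-1}GF\,d\nu$. Each $\xi_j$ has law $g^2d\mu$ by the Euler--Lagrange equation, and $(E,P)$ has the same law as under $M^{-1}F^2d\nu$. Put
$$
a_j=\frac{\nabla g(\xi_j)}{g(\xi_j)},\qquad b=\frac{\nabla_PF}F,\qquad b_j=\frac{\nabla_jF}F .
$$
The numerators vanish almost everywhere on the zero sets of the denominators, and we define the quotients to be zero there.

Let $R$ be the reflection in $e^\perp$, which exchanges $\omega_1$ and $\omega_2$, and let $\pi$ be the orthogonal projection onto $\omega_1^\perp$. We define four vectors in $\omega_1^\perp$ by
$$
v_1=\sqrt{r_1}\,\pi a_1,\quad v_2=\sqrt{r_2}\,\pi Ra_2,\quad w_1=\sqrt{r_1}\,\pi b,\quad w_2=\sqrt{r_2}\,\pi Rb,
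$$
and we write $v=(v_1,v_2)$ and $w=(w_1,w_2)$. The function $g$ is radial if and only if the finite quantity
$$
\cJ=\E|v|^2=2\int r\Big|\nabla g-\omega\,\partial_rg\Big|^2d\mu
$$
vanishes. The following inequality is the basis of the proof.

\begin{lemma}\label{key}
We have $\E\,\cI\le0$, where
$$
\cI=|v-w|^2+\tfrac12v\cdot(v-w)+\tfrac12\sqrt{\tfrac{r_2}{r_1}}\,v_1\cdot(v_2+w_2)+\tfrac12\sqrt{\tfrac{r_1}{r_2}}\,v_2\cdot(v_1+w_1).
$$
\end{lemma}

\begin{proof}
The Euler--Lagrange equation reads $Mg(\xi_1)=\int F\,g(\xi_2)K\,d\mu(\xi_2)$. We differentiate it in the sense of distributions. The set $\omega_1=\omega_2$ causes no difficulty: since $K(1-\gamma)^{-1/2}\le CK^{1/2}$, the terms produced by a cutoff near it tend to zero.

The weight $K$ does not depend on $r_1$. Differentiating in $r_1$ and testing against $r\partial_rg$, we get
$$
\E\big[r_j(\omega_j\cdot a_j)\,\omega_j\cdot(a_j-b_j)\big]=0
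$$
for $j=1$, and for $j=2$ by symmetry. Hence $\E[r_j(\omega_j\cdot b_j)\,\omega_j\cdot(a_j-b_j)]\le0$. On the other hand, \eqref{Fid} gives $\sum_j\E[r_jb_j\cdot(a_j-b_j)]=0$. Subtracting the radial parts leaves
\begin{equation}\label{first}
\E[w\cdot(v-w)]\ge0,\quad\text{and therefore also}\quad \E[v\cdot(v-w)]\ge0.
\end{equation}

For the angular derivative, fix $\omega_1$ and $Y\perp\omega_1$. The field
$$
RY=Y+\frac{Y\cdot\omega_2}{1-\gamma}(\omega_1-\omega_2)=\nabla_{\omega_2}(Y\cdot\omega_2)+\frac{Y\cdot\omega_2}{1-\gamma}\nabla_{\omega_2}\gamma
$$
is tangent to the sphere at $\omega_2$. Linear functions are eigenfunctions of the spherical Laplacian with eigenvalue $1-d$, and from this we calculate that
\begin{equation}\label{div}
\mathrm{div}_{\omega_2}(RY)=-(d-2)\frac{Y\cdot\omega_2}{1-\gamma},\qquad RY\cdot\nabla_{\omega_2}K=Y\cdot\nabla_{\omega_1}K=-\alpha K\frac{Y\cdot\omega_2}{1-\gamma}.
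\end{equation}
As $d-2=2\alpha+1$, we have $Y\cdot\nabla_{\omega_1}K=\frac\alpha{3\alpha+1}\mathrm{div}_{\omega_2}(K\,RY)$. Now let $Y=Y(\xi_1)\perp\omega_1$ be a test vector field. Integration by parts in $\omega_2$ gives
$$
M\int r\,Y\cdot\nabla g\,d\mu=\int\Big(r_1\,g(\xi_2)\,Y\cdot\nabla_1F-\frac{\alpha}{3\alpha+1}\,r_2\,RY\cdot\nabla_2\big(Fg(\xi_2)\big)\Big)d\nu .
$$
Each term is absolutely convergent and bounded by $C\|r^{1/2}Y\|$. This follows from the Cauchy--Schwarz inequality, the bounds $\sqrt{r_2/r_1}\le2S$ and $\Pi(KS^2)\le K_d$, Lemma~\ref{reg} and \eqref{Fid}. We may therefore take $Y=\pi\nabla g$, which yields
$$
\Big(3+\frac1\alpha\Big)\E[v_1\cdot(v_1-w_1)]+\E\Big[\sqrt{\tfrac{r_2}{r_1}}\,v_1\cdot(v_2+w_2)\Big]=0.
$$
The same holds with the indices exchanged. Using these two identities in the definition of $\cI$, we find that
$$
\E\,\cI=-\E[w\cdot(v-w)]-\frac1{2\alpha}\E[v\cdot(v-w)],
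$$
which is nonpositive by \eqref{first}.
\end{proof}

The form $\cI$ is not pointwise nonnegative. Its negative part will be expressed in terms of
$$
\cN=|v|^2-\frac2S\,v_1\cdot v_2\qquad\text{and}\qquad\Lambda=\frac{|P\wedge b|}{\sqrt E}.
$$
Observe that $\cN\ge0$, that $\Lambda$ is a function of $(E,P)$, and that $\Lambda\le|w|$.

\begin{lemma}\label{hilbert}
For nonnegative functions $m$ and $n$ of $(\xi_1,\xi_2)$,
$$
\E\big[m\Lambda\sqrt{\cN}\,\big]\le\cJ^{1/2}\big(\E[\Pi(Km^2)\Lambda^2]\big)^{1/2},\qquad
\E\big[n|v_1||v_2|\big]\le\tfrac12\cJ\sup\Pi(Kn^2)^{1/2}.
$$
\end{lemma}

\begin{proof}
Apply the Cauchy--Schwarz inequality in $L^2(\mu\times\mu)$, placing $K$ with $F$. Since $M\ge1$, the two estimates follow from
$$
\int\cN G^2\,d\mu d\mu\le\cJ\qquad\text{and}\qquad\int|v_1|^2|v_2|^2G^2\,d\mu d\mu=\tfrac14\cJ^2 .
$$
The second of these is immediate, as is $\int|v|^2G^2d\mu d\mu=\cJ$. It remains to see that the cross term in $\cN$ has the right sign. Writing $E^{-1}=\int_0^\infty e^{-\lambda r_1}e^{-\lambda r_2}d\lambda$, we have
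$$
\int\frac2Sv_1\cdot v_2\,G^2d\mu d\mu=\int_0^\infty\!\!\iint R\nabla h_\lambda(\omega_1)\cdot\nabla h_\lambda(\omega_2)\,d\omega_1d\omega_2\,d\lambda,
$$
where $h_\lambda(\omega)=\int_0^\infty e^{-\lambda r}g(r\omega)^2r^{3\alpha+1}dr$ belongs to $W^{1,1}(\Sp^{d-1})$. For smooth $h$, by \eqref{div} and two integrations by parts, the inner double integral equals
$$
(d-2)\iint(-\Delta h)(\omega_1)\,h(\omega_2)\log\frac1{1-\gamma}\,d\omega_1d\omega_2 .
$$
The kernel $\log\frac1{1-\gamma}=\sum_{j\ge1}\gamma^j/j$ is rotation invariant and positive semidefinite, so this is nonnegative on expanding in spherical harmonics. By density the same is true for $h_\lambda$.
\end{proof}

\section{Proof of Theorem \ref{radial} -- the pointwise bounds}\label{pointwise}

This section is elementary and does not involve the dimension. By symmetry we may suppose that $r_1\le r_2$. Define $\psi\in[0,\frac\pi4)$ by $\cos2\psi=1/S$. Then
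\begin{gather*}
\sqrt{2r_1/E}=\cos\psi-\sin\psi,\qquad\sqrt{2r_2/E}=\cos\psi+\sin\psi,\qquad (r_2/r_1)^{\pm1/2}=S\pm T,\\
T=S\sin2\psi,\qquad T\sin\psi=(S-1)\cos\psi,\qquad T\cos\psi=(S+1)\sin\psi.
\end{gather*}
Put $U=(v_1+v_2)/\sqrt2$ and $V=(v_1-v_2)/\sqrt2$, and define $U',V'$ from $w$ in the same way. Then $\cN=2\sin^2\psi\,|U|^2+2\cos^2\psi\,|V|^2$ and
\begin{align*}
\cI={}&|v-w|^2+\tfrac12|v|^2+\tfrac S2(|U|^2-|V|^2)\\
&+\tfrac12U\cdot\big((S-1)U'-TV'\big)+\tfrac12V\cdot\big(TU'-(S+1)V'\big).
\end{align*}

A vector in $\omega_1^\perp$ has a component orthogonal to the plane of $\omega_1$ and $\omega_2$, marked $\perp$, and a scalar component in that plane, marked $\parallel$. Let
$$
B=\sqrt E\,b_\perp,\qquad L=\sqrt{r_1/E}\,w_{1\parallel}-\sqrt{r_2/E}\,w_{2\parallel}=V'_\parallel\cos\psi-U'_\parallel\sin\psi .
$$
Then $U'_\perp=B\cos\psi$ and $V'_\perp=-B\sin\psi$. As $R$ reverses the orientation of the plane, $\pm L$ is the component of $E^{-1/2}P\wedge b$ in that plane. Therefore
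\begin{equation}\label{LB}
|L|=|y|\Lambda,\qquad p|B|=\sqrt{1-y^2}\,\Lambda,
\end{equation}
where $y$ is the cosine of the angle between the projections of $e$ and $b$ onto $P^\perp$. When $\Lambda=0$, we define $y$ using any unit vector in $P^\perp$ that depends only on $P$.

Put $\ell=V_\parallel\cos\psi-U_\parallel\sin\psi$, so that $|v_\parallel-w_\parallel|^2\ge(\ell-L)^2$. We obtain $\cI\ge\cI_\perp+\cI_\parallel$, where
\begin{align}
\cI_\perp&=\tfrac32|v|^2+\tfrac S2(|U|^2-|V|^2)-(3-S)\cos\psi\,U\cdot B+(3+S)\sin\psi\,V\cdot B+|B|^2,\label{Iperp}\\
\cI_\parallel&=(\ell-L)^2+\tfrac12|v|^2+\tfrac S2(U^2-V^2)-SL(V\cos\psi+U\sin\psi).\label{Ipar}
\end{align}
Here and below, $v$, $U$ and $V$ stand for the relevant components when only one of the two forms is under discussion. Similarly $\cN=\cN_\perp+\cN_\parallel$.

\begin{lemma}\label{PW1}
Let $n=S-\min(1,2/S)$ and define $m\ge0$ by
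$$
S^{-3}m^2=\frac{T^2}3\Big(\frac{1-y^2}{p^2}+y^2\Big)+\frac87\,\frac p{\sqrt q}\,\frac{|y|^3}{\sqrt{1-y^2}}.
$$
Then
$$
\cI\ge\tfrac25|v|^2+\tfrac9{25}\Lambda^2-m\Lambda\sqrt{\cN}-n|v_1||v_2|.
$$
Moreover $S^{-3}n^2\le\min\big(\frac1{16}T^2,\frac14T^4\big)$.
\end{lemma}

\begin{proof}
We have $|U|^2-|V|^2=2v_1\cdot v_2$. At the cost of $n|v_1||v_2|$, we may therefore replace the coefficient $S/2$ in \eqref{Iperp} and \eqref{Ipar} by $\frac12\min(1,2/S)$. Call the new forms $\cI'_\perp$ and $\cI'_\parallel$. We will show that
\begin{align}
\cI'_\perp&\ge\tfrac25|v_\perp|^2+\tfrac9{25}|B|^2-\big(\tfrac13T^2S^3|B|^2\cN_\perp\big)^{1/2},\label{goalperp}\\
\cI'_\parallel+\tfrac9{25}q|B|^2&\ge\tfrac25|v_\parallel|^2+\tfrac9{25}L^2-\Big(\tfrac13T^2L^2+\tfrac87\frac{|L|^3}{\sqrt q|B|}\Big)^{1/2}(S^3\cN_\parallel)^{1/2}.\label{goalpar}
\end{align}
Adding these, and using \eqref{LB} and the Cauchy--Schwarz inequality, gives the lemma. If $L=0$, the last quotient is read as zero.

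\smallskip
\textit{The case $S\le2$.} Put $h=S-1$ and $\sigma=\sin^2\psi=\frac{S-1}{2S}$, so that $\sigma\le\frac14$ and $h\ge2\sigma$. Minimising over $U$ and using $0\le3-S\le2(1-\sigma)$, we get
$$
\cI'_\perp-\tfrac25|v|^2-\tfrac9{25}|B|^2\ge\tfrac35|V|^2-(3+S)\sqrt\sigma\,|V||B|+\big(\tfrac{16}{25}-\tfrac58(1-\sigma)^3\big)|B|^2 .
$$
The last coefficient is at least $\frac3{200}+\frac{15}8\sigma(1-\sigma)$. Since $\cN_\perp\ge2\cos^2\psi\,|V|^2$, the error term in \eqref{goalperp} is at least
$$
\sqrt{\tfrac23}\,(S+1)S^{3/2}\sqrt\sigma\,|V||B|\ge\tfrac45(2+4h)\sqrt\sigma\,|V||B|.
$$
The coefficient of $\sqrt\sigma|V||B|$ left to absorb is at most $2.4-2.2h\le2.4-4.4\sigma$. So it suffices that
$$
\sigma(2.4-4.4\sigma)^2\le0.036+4.5\sigma(1-\sigma).
$$
The left-hand side is at most $5.76\sigma-16\sigma^2$, and $0.036-1.26\sigma+11.5\sigma^2$ has negative discriminant. This proves \eqref{goalperp}.

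For \eqref{goalpar}, put $\rho=\sigma/(\frac35+\sigma)=5h/(11S-5)$. The minimum over $U$ of $\cI'_\parallel-\frac25|v|^2$ is
$$
\lambda V^2-\big(2+S-\rho(2-S)\big)\cos\psi\,VL+\big(1-\tfrac14\rho(2-S)^2\big)L^2,\qquad \lambda=\frac{25-7S}{5(11S-5)}.
$$
We have $\frac14\rho(2-S)^2\le\frac5{24}h(1-h)^2\le\frac1{25}$. Hence
$$
\cI'_\parallel+\tfrac9{25}q|B|^2-\tfrac25|v|^2-\tfrac9{25}L^2\ge\lambda V^2-f|V||L|+D\ge-\big(f|L|-2\sqrt{\lambda D}\big)_+|V|,
$$
where $f=(2+S)\cos\psi$ and
$$
D=\tfrac35L^2+\tfrac9{25}q|B|^2\ge2\big(\tfrac{27}{125}\big)^{1/2}\sqrt q\,|L||B|.
$$
For $X,Z>0$ we have $(X-Z)_+\le\min(X,X^2/(4Z))$. Combine the squares of these two bounds with weights $\theta$ and $1-\theta$, where $\theta=\frac23T^2S^3/(2+S)^2\in[0,1]$. This gives
$$
\frac{(f|L|-2\sqrt{\lambda D})_+^2}{2\cos^2\psi}\le\tfrac13T^2S^3L^2+(1-\theta)\frac{(2+S)^4\cos^2\psi}{128\lambda}\,\frac{L^4}D .
$$
Since $\frac{135}{256}(\frac{125}{27})^{1/2}<\frac87$, inequality \eqref{goalpar} follows once we show that
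$$
(1-\theta)\frac{(2+S)^4\cos^2\psi}{\lambda}=\frac{5(2+S)^2(S+1)(11S-5)}{2S}\cdot\frac{(2+S)^2-\frac23T^2S^3}{25-7S}\le135S^3.
$$
This is a consequence of the two identities
\begin{align*}
108S^3-(2+S)^2(S+1)(11S-5)&=(S-1)^2(20+36S-11S^2),\\
\tfrac12S(25-7S)-(2+S)^2+\tfrac23T^2S^3&=(S-1)\big(\tfrac23(S+1)S^3-\tfrac92S+4\big).
\end{align*}
Both right-hand sides are nonnegative on $[1,2]$, the second because $(S+1)S^3\ge2+7h$.

\smallskip
\textit{The case $S\ge2$.} Now the part of $\cI'_\perp$ which is quadratic in $v$ is at least $|v|^2$. The corresponding part of $\cI'_\parallel$ equals $\frac12|v|^2+(U\cos\psi-V\sin\psi)^2$. The terms without $v$ are $|B|^2$ and $L^2$. By the Cauchy--Schwarz inequality, the square of the linear part of $\cI'_\perp$ is at most
$$
\Big(\frac{(3-S)^2(S+1)}{2(S-1)}+\frac{(3+S)^2(S-1)}{2(S+1)}\Big)|B|^2\cN_\perp\le\Big(\frac12+\frac{25}{18}\Big)T^2|B|^2\cN_\perp .
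$$
The linear part of $\cI'_\parallel$ is $-L((S+2)V\cos\psi+(S-2)U\sin\psi)$, whose square is at most $(4+S^2)L^2\cN_\parallel$. As $\frac13S^3\ge2$ and $\frac13T^2S^3\ge4+S^2$, both \eqref{goalperp} and \eqref{goalpar} follow.

\smallskip
\textit{The bounds for $n$.} If $S\le2$, then $n=h\le T^2/2$. Also $16n^2\le T^2S^3$ amounts to $h^4+5h^3+9h^2-9h+2\ge0$. This holds because $5h^3\ge2.4h-0.64$ and $9h^2-6.6h+1.36$ has negative discriminant. If $S\ge2$, then $n^2\le T^2(S^2-2)/S^2\le T^2S^3/16$, and $T^2\ge3$.
\end{proof}

In high dimensions we also need to know that there is no error at all away from the set
$$
\Omega=\Big\{T^2+\frac{p^2y^2}{1-y^2}>\frac17\Big\}.
$$

\begin{lemma}\label{PW2}
If $0\le\kappa\le(1+7p^2)^{-1}$, then $\cI\ge\frac14|v|^2+\kappa\Lambda^2$ outside $\Omega$.
\end{lemma}

\begin{proof}
Outside $\Omega$ we have $T^2\le\frac17$ and $L^2\le(\frac17-T^2)|B|^2$. Use the rotated coordinates $X=U_\perp\cos\psi-V_\perp\sin\psi$, $Z=U_\perp\sin\psi+V_\perp\cos\psi$ and $o=U_\parallel\cos\psi+V_\parallel\sin\psi$. Then \eqref{Iperp} and \eqref{Ipar} become
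\begin{align*}
\cI_\perp&=2|X|^2+|Z|^2+TZ\cdot(X+B)-2X\cdot B+|B|^2,\\
\cI_\parallel&=o^2+\ell^2-To(\ell+L)-3\ell L+L^2.
\end{align*}
Put $\tau=T^2/3\le\frac1{21}$. Minimising over $Z,X$ and over $o,\ell$, we find that
\begin{align*}
\cI_\perp-\tfrac14|v_\perp|^2&\ge\frac{3-19\tau}{7-4\tau}|B|^2\ge\big(\tfrac37-T^2\big)|B|^2,\\
\cI_\parallel-\tfrac14|v_\parallel|^2&\ge-\frac{6+19\tau}{3-4\tau}L^2\ge-(2+4T^2)L^2.
\end{align*}
Since $(2+\kappa+4T^2)(\frac17-T^2)\le\frac17(2+\kappa)-T^2$, it follows that
$$
\cI-\tfrac14|v|^2-\kappa\Lambda^2\ge\tfrac17\big(1-\kappa(1+7p^2)\big)|B|^2\ge0,
$$
as required.
\end{proof}

\section{Proof of Theorem \ref{radial} -- averaging the errors}\label{averages}

Suppose that, for some $\epsilon>0$, some bounded $\kappa=\kappa(p)>0$ and some $m,n\ge0$,
\begin{equation}\label{general}
\cI\ge\epsilon|v|^2+\kappa\Lambda^2-m\Lambda\sqrt{\cN}-n|v_1||v_2|.
\end{equation}
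Put
$$
A_1=\tfrac12\sup\Pi(Kn^2)^{1/2},\qquad A_2=\sup\frac{\Pi(Km^2)}{4\kappa}.
$$
By Lemmas \ref{key} and \ref{hilbert},
$$
0\ge(\epsilon-A_1)\cJ+\E[\kappa\Lambda^2]-2\big(A_2\,\cJ\,\E[\kappa\Lambda^2]\big)^{1/2}\ge(\epsilon-A_1-A_2)\cJ .
$$
Thus $\cJ=0$, and the theorem is proved, provided that
\begin{equation}\label{crit}
A_1+A_2<\epsilon.
\end{equation}

We check this using \eqref{PiK} and $T^2=p^2z^2/q$. The vector $b$ is fixed once $(E,P)$ is. So, under $\langle\cdot\rangle$, the variables $z$ and $y$ are independent and are distributed as a coordinate on $\Sp^{d-1}$ and on $\Sp^{d-2}$ respectively. In particular
$$
\langle z^2\rangle=\frac1d,\quad\langle z^4\rangle=\frac3{d(d+2)},\quad\langle y^2\rangle=\frac1{d-1},
$$
and, with $\mathrm B$ the beta function,
$$
\beta_d:=\Big\langle\frac{|y|^3}{\sqrt{1-y^2}}\Big\rangle=\frac1{\alpha(\alpha+1)\mathrm B(\frac12,\alpha+\frac12)}.
$$
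We will also use that the maximum of $p^{2i}q^j$ is $i^ij^j/(i+j)^{i+j}$, and that
\begin{equation}\label{rec}
K_6=\frac{3465\pi}{4096},\qquad K_7=\frac72,\qquad\frac{K_{d+2}}{K_d}=\frac{3(3\alpha+2)(3\alpha+4)}{4(2\alpha+1)(2\alpha+3)}.
\end{equation}

\medskip
\textit{Dimensions $6\le d\le11$.} Lemma~\ref{PW1} gives \eqref{general} with $\epsilon=\frac25$ and $\kappa=\frac9{25}$. Since $1-y^2+p^2y^2\le1$,
$$
A_1\le\frac18\Big(\frac{K_d}d\max p^2q^{\alpha-\frac32}\Big)^{1/2},\qquad
A_2\le\frac{25K_d}{36}\Big(\frac1{3d}+\frac87\beta_d\max pq^{\alpha-1}\Big).
$$
For $d=6$ these bounds are $\frac18(K_6/6)^{1/2}=0.0831\ldots$ and $\frac{25}{36}(\frac1{18}+\frac4{35})K_6=0.3134\ldots$. The table lists all the values, rounded up.
$$
\begin{array}{c|cccccc}
d&6&7&8&9&10&11\\ \hline
K_d&2.658&3.5&4.589&6&7.833&10.215\\
\beta_d&0.2&0.1415&0.1072&0.0849&0.0695&0.0583\\
A_1&0.084&0.055&0.048&0.045&0.043&0.043\\
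A_2&0.314&0.268&0.260&0.271&0.294&0.328
\end{array}
$$
In each case $A_1+A_2<\frac25$, which is \eqref{crit}.

\medskip
\textit{Dimension $d=12$.} Lemmas \ref{PW1} and \ref{PW2} together give \eqref{general} with
$$
\epsilon=\tfrac14,\qquad\kappa=\min\Big(\frac9{25},\frac1{1+7p^2}\Big),
$$
and with $m\mathbf 1_\Omega$ and $n\mathbf 1_\Omega$ in place of $m$ and $n$. Here $K_{12}=13.3096\ldots$ and $\beta_{12}=\frac{35}{704}$. The bound $S^{-3}n^2\le\frac14T^4$ gives $\Pi(Kn^2)\le\frac1{224}K_{12}\,p^4q^2$, so that $A_1<0.031$.

In the term $T^2(1-y^2)/(3p^2)$ of $S^{-3}m^2$ we use $\mathbf 1_\Omega\le7(T^2+p^2y^2/(1-y^2))$, and in the other two terms we use $\mathbf 1_\Omega\le1$. This yields
\begin{align*}
\Pi(Km^2\mathbf 1_\Omega)&\le K_{12}\Big(\frac5{88}\,pq^{7/2}+\frac5{132}\,p^2q^2+\frac2{99}\,p^2q^3\Big)\\
&\le0.757\,pq^{7/2}+0.505\,p^2q^2+0.269\,p^2q^3=:\Phi.
\end{align*}
Maximising term by term, we have $\Phi<0.271$ and $p^2\Phi<0.077$. Hence
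$$
A_2\le\tfrac14\max\big(\tfrac{25}9\cdot0.271,\ 0.271+7\cdot0.077\big)<0.203,
$$
and $A_1+A_2<\frac14$.

\medskip
\textit{Dimensions $d\ge13$.} We keep the choices made for $d=12$ and show that $A_1$ and $A_2$ are no larger than in that dimension. Put $W=q(1-z^2)(1-y^2)$. The first two coordinates $(x_1,x_2)$ of a point of $\Sp^{d-1}$ have density $\frac{d-2}{2\pi}(1-x_1^2-x_2^2)^{\alpha-1/2}$. So for $H=H(p,z,y)\ge0$, formula \eqref{PiK} becomes
\begin{equation}\label{joint}
\Pi(KH)=\frac{(d-2)K_d}{2\pi}\int_{-1}^1\!\int_{-1}^1W^{\alpha-\frac12}S^{-3}H\sqrt{1-z^2}\,dzdy .
\end{equation}
The functions $S$, $m$, $n$ and $\mathbf 1_\Omega$ of $(p,z,y)$ do not depend on $d$. On $\Omega$ we have, by \eqref{geom},
$$
\frac17<T^2+\frac{S^2p^2y^2}{1-y^2}=\frac{c(1-W-c)}W\le\frac{(1-W)^2}{4W},
$$
which forces $W<\frac{12}{25}$. By \eqref{joint}, it is now enough to know that
$$
(d-2)K_d\big(\tfrac{12}{25}\big)^{\frac{d-12}2}\le10K_{12}\qquad\text{for all $d\ge12$}.
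$$
For $d=13$ this holds because $K_{13}=\frac{52}3$ and $11K_{13}/(10K_{12})<1.44<(\frac{25}{12})^{1/2}$. By \eqref{rec}, for $d\ge12$,
$$
\frac{dK_{d+2}}{(d-2)K_d}=\frac34\cdot\frac{3\alpha+2}{2\alpha+1}\cdot\frac{3\alpha+4}{2\alpha+1}\le\frac34\cdot\frac{31}{20}\cdot\frac{35}{20}<\frac{25}{12},
$$
and the other cases follow by induction. Thus \eqref{crit} holds for every $d\ge6$, and Theorem~\ref{radial} is proved. \qed

\begin{thebibliography}{MM}

\bibitem{BBCH} J. Bennett, N. Bez, A. Carbery and D. Hundertmark, \textit{Heat-flow monotonicity of Strichartz norms}, Anal. PDE \textbf{2} (2009), 147--158.

\bibitem{BJ} N. Bez and C. Jeavons, \textit{A sharp Sobolev--Strichartz estimate for the wave equation}, Electron. Res. Announc. Math. Sci. \textbf{22} (2015), 46--54.

\bibitem{BJO} N. Bez, C. Jeavons and T. Ozawa, \textit{Some sharp bilinear space-time estimates for the wave equation}, Mathematika \textbf{62} (2016), 719--737.

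\bibitem{BJOS} N. Bez, C. Jeavons, T. Ozawa and H. Saito, \textit{A conjecture regarding optimal Strichartz estimates for the wave equation}, New Trends in Analysis and Interdisciplinary Applications, Birkh\"auser (2017), 293--299.

\bibitem{BR} N. Bez and K.M. Rogers, \textit{A sharp Strichartz estimate for the wave equation with data in the energy space}, J. Eur. Math. Soc. \textbf{15} (2013), 805--823.

\bibitem{CLL} E.A. Carlen, E.H. Lieb and M. Loss, \textit{A sharp analog of Young's inequality on $S^N$ and related entropy inequalities}, J. Geom. Anal. \textbf{14} (2004), 487--520.

\bibitem{CS} M. Christ and S. Shao, \textit{On the extremizers of an adjoint Fourier restriction inequality}, Adv. Math. \textbf{230} (2012), 957--977.

\bibitem{FVV} L. Fanelli, L. Vega and N. Visciglia, \textit{Existence of maximizers for Sobolev--Strichartz inequalities}, Adv. Math. \textbf{229} (2012), 1912--1923; arXiv:1103.4751.

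\bibitem{Foschi} D. Foschi, \textit{Maximizers for the Strichartz inequality}, J. Eur. Math. Soc. \textbf{9} (2007), 739--774.

\bibitem{FL} R.L. Frank and E.H. Lieb, \textit{A new, rearrangement-free proof of the sharp Hardy--Littlewood--Sobolev inequality}, Oper. Theory Adv. Appl. \textbf{219}, Birkh\"auser (2012), 55--67.

\bibitem{GN} F. Gon\c{c}alves and G. Negro, \textit{Local maximizers of adjoint Fourier restriction estimates for the cone, paraboloid and sphere}, arXiv:2003.11955.

\bibitem{Negro0} G. Negro, \textit{A sharpened Strichartz inequality for the wave equation}, arXiv:1802.04114.

\bibitem{Negro} G. Negro, \textit{A sharpened energy-Strichartz inequality for the wave equation}, arXiv:2207.06350.

\bibitem{st} R.S. Strichartz, \textit{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. \textbf{44} (1977), 705--714.

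\end{thebibliography}
\end{document}
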